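\documentclass[reqno,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Dancer's conjecture up to dimension seven]{Dancer's conjecture up to dimension seven for multi-well nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that bounded stable solutions of $-\Delta u=f(u)$ in $\R^n$, $n\le7$, are one dimensional whenever $f$ is smooth, its zeros are simple, and its heteroclinic orbits join absolute minima of the potential. This class contains every nondegenerate bistable nonlinearity, with no symmetry or balance condition, and the nondegenerate multi-well potentials with wells of equal depth. No bound on the energy is assumed, and the dimension is optimal. De Giorgi's conjecture for the same class follows in dimensions $n\le8$.
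\end{abstract}
\maketitle

\section{Introduction}
This paper is about bounded solutions of
\begin{equation}\label{eqn}
-\Delta u=f(u)\quad\text{in }\R^n
\end{equation}
that are stable, in the sense that
\begin{equation}\label{stab}
\int_{\R^n}\big(|\nabla\psi|^2-f'(u)\psi^2\big)\ge0\quad\text{for all }\psi\in C_0^\infty(\R^n).
\end{equation}
We call $u$ one dimensional if it is a function, possibly constant, of one linear coordinate. Dancer \cite{Da} asked whether stability forces this symmetry in low dimensions, whatever $f$ is. The range $n\le8$ that he proposed has to be lowered by one, because Pacard and Wei \cite{PW} found a counterexample in $\R^8$ for $f(u)=u-u^3$.

\begin{conjecture}\label{conj}
If $n\le7$, every bounded stable solution of \eqref{eqn} is one dimensional.
\end{conjecture}

Monotone solutions are stable, so this is close to De Giorgi's conjecture that bounded solutions with $\partial_nu>0$ are one dimensional for $n\le8$. The latter was proved for $n=2$ in \cite{GG}, for $n=3$ in \cite{AC}, and for $n\le8$ by Savin \cite{Sa} when $u$ tends to the wells of a double-well potential as $x_n\to\pm\infty$. It fails for $n\ge9$ \cite{dPKW}.

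Write $f=-W'$. By a \emph{layer} we mean a bounded nonconstant stable solution of $g''=W'(g)$ on $\R$. A layer is strictly monotone and joins two zeros of $f$ at which $W$ has the same value. The known cases of Conjecture \ref{conj} in dimensions $n\ge3$ fall into two groups.

In the first group there are no layers, and $u$ is constant. Dupaigne and Farina \cite{DF} proved this for $f\ge0$ and $n\le10$, using the estimates of \cite{CFRS}. Liu, Wang, Wei and Wu \cite{LWWW} proved it for sign-changing $f$, assuming the absence of layers and a nondegeneracy condition at the zeros.

The second group concerns the Allen--Cahn equation. The case $n=3$ was settled in \cite{L3} and \cite{CFFFS}. Under the energy bound $\int_{B_R}(|\nabla u|^2+W(u))\le CR^{n-1}$, the case $n=4$ is due to Florit-Simon and Serra \cite{FSS}, and $n\le7$ to Liu, Luo, Wang, Wei, Wei and Wu \cite{L7}. A recent manuscript of OpenAI \cite{OAI} proves the conjecture for $n\le7$ with no energy bound, for the single nonlinearity $f(u)=u-u^3$. Long and Zou \cite{LZ} extended that result to finite Morse index for $4\le n\le7$. To our knowledge, no other nonlinearity with layers has been treated in dimensions $4\le n\le7$ without an energy bound.

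We work under the following two conditions.
\begin{description}
\item[(A1). Simple zeros] $f\in C^\infty(\R)$, and $f'(a)\ne0$ whenever $f(a)=0$.
\item[(A2). Layers join absolute minima] Every layer $g$ satisfies $W(g(\pm\infty))=\inf_\R W$.
\end{description}
Condition (A2) is empty when there are no layers, which is the situation of \cite{LWWW}. It holds whenever all local minima of $W$ are absolute, for instance for $W=u^2(1-u^2)^2$ and $W=1+\cos u$. It also holds for every bistable $f$. No symmetry or convexity of $W$ is required, and the two ends of a layer may decay at different rates.

\begin{theorem}\label{main}
Assume {\rm(A1)}, {\rm(A2)} and $n\le7$. Then every bounded stable solution of \eqref{eqn} is one dimensional.
\end{theorem}

The bistable case deserves a separate statement.

\begin{corollary}
Let $f\in C^\infty(\R)$ have exactly three zeros $a<\theta<b$, with $f'(a),f'(b)<0<f'(\theta)$. Then Conjecture \ref{conj} holds for $f$.
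\end{corollary}

We also obtain De Giorgi's conjecture for this class, with no condition at infinity.

\begin{corollary}\label{cor}
Assume {\rm(A1)}, {\rm(A2)} and $n\le8$. Then every bounded solution of \eqref{eqn} with $\partial_nu>0$ is one dimensional.
\end{corollary}

\begin{remark}
Both dimensions are optimal, by \cite{PW} and \cite{dPKW}. Conjecture \ref{conj} is not proved here for all $f$. We do not treat degenerate zeros, or layers between non-absolute minima of $W$. Condition {\rm(A2)} is used only to obtain Modica's inequality in \S\ref{s:red}.
\end{remark}

Apart from standard elliptic theory, the proof of Theorem \ref{main} relies on four known results. Let $e(u)=\frac12|\nabla u|^2+W(u)$ and $P=W(u)-\frac12|\nabla u|^2$.
\begin{enumerate}
\item (Sternberg--Zumbrun \cite{SZ}.) With $|B(u)|^2=|\nabla^2u|^2-|\nabla|\nabla u||^2$, stable solutions satisfy
\begin{equation}\label{SZ}
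\int|B(u)|^2\phi^2\le\int|\nabla u|^2|\nabla\phi|^2.
\end{equation}
\item (Modica \cite{Mo,Mo2}.) If $W\ge0$, bounded solutions satisfy $P\ge0$, and they are constant if $W(u)$ vanishes somewhere. Moreover $M(\rho)=\rho^{1-n}\int_{B_\rho}e(u)$ satisfies
\begin{equation}\label{mono}
M'(\rho)=\rho^{1-n}\int_{\partial B_\rho}|\partial_\rho u|^2+\rho^{-n}\int_{B_\rho}P.
\end{equation}
\item (Wang \cite[Theorem 11.1]{Wa}.) Let $W>0$ on $(-1,1)$, with nondegenerate zeros at $\pm1$. An entire solution with values in $[-1,1]$ for which $M(\infty)$ is at most that of a layer is one dimensional.
\item (The stable Bernstein theorem.) A complete connected two-sided stable minimal hypersurface immersed in $\R^n$, $3\le n\le7$, is a hyperplane. The last case $n=7$ is due to Hong, Li and Wang, and the full statement is \cite[Corollary 1.2]{HLW}. For $n=4,5,6$ see \cite{CL,CLMS,Ma}.
\end{enumerate}

As in \cite{LWWW}, we isolate a bad set where $u$ is far from one dimensional, and we measure everything against its size $N$. Away from this set, a level set $\Sigma$ of $u$ consists of almost minimal sheets. Let $D(T)$ be the total curvature and interaction carried by the part of $\Sigma$ where the reach, that is, the radius of the largest pair of tangent balls, is at most $T$. The Bernstein theorem and the instability of interacting sheets show that $D(T)$ grows essentially no faster than $T^{n-3}N$. A differential inequality for the reach shows that it grows at least like $T^{4.2}N$. For $n\le7$ the bad set must therefore be empty. We never need to bound the number of sheets.

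Several ideas come from earlier work. The defect function $w$ below, and the use of a penalized reach in the stability inequality, are central in \cite{OAI} and \cite{LZ}. For $f=u-u^3$, Lemma \ref{l:harnack} and a form of Proposition \ref{p:force} can be found in \cite{LZ}. We use no result from these two papers. Unlike them, we rely on the Bernstein theorem and do not pass through the case of bounded energy density. The two-point computation in \S\ref{s:reach} goes back to Andrews \cite{An} and Brendle \cite{Br}. Proposition \ref{p:toda} adapts an argument of Crandall--Rabinowitz \cite{CR} and Farina \cite{Fa}. Proposition \ref{p:decay} is a curvature estimate in the line of Wang--Wei \cite{WW} and Chodosh--Mantoulidis \cite{CM}.

{\bf Notation.} We put $m=n-1$, $\alpha=1/100$ and
\[\eta(X)=(1+|X|/R)^{-n},\qquad R\ge1.\]
Then $|\nabla\eta|\le n\eta/(R+|X|)$. By approximation, $\eta$ may be used as a cut-off function. We fix a smooth nondecreasing $\chi_0$ with $\chi_0=0$ on $(-\infty,1]$ and $\chi_0=1$ on $[2,\infty)$. Constants $c,C>0$ may depend on $n$, $f$ and $u$, but not on the parameters $R$ and $T$ unless indicated. We write $O(t^{a+})$ for a quantity that is $O(t^{a+\eps})$ for every $\eps>0$. For functions defined on a hypersurface, $\nabla$ and $\Delta$ are intrinsic.

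\section{Proof of Theorem \ref{main}}
Assuming that $u$ is not one dimensional, we shall prove two incompatible bounds on $D(T)$, in Propositions \ref{p:upper} and \ref{p:lower}. After adding variables we may suppose $n\ge3$. The restriction $n\le7$ is not used before \S\ref{s:decay}.

\subsection{Reduction to two wells}\label{s:red}
A \emph{limit} of a solution $v$ is a locally smooth limit of translates of $v$. If $v$ is bounded and stable, so are its limits. A one dimensional limit is either a constant at which $W''>0$, or a layer. In both cases $P$ is constant and equals a critical value of $W$. By (A1), only finitely many such values occur.

\begin{lemma}\label{l:limits}
Let $v$ be a bounded stable solution.
\begin{enumerate}
\item[(i)] For each $\eps>0$ there is $\delta_0>0$ with the following property. If $\int_{B_1(X)}|B(v)|^2<\delta_0$, then $v(X+\cdot)$ is $\eps$-close in $C^2(B_1)$ to a one dimensional limit of $v$.
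\item[(ii)] If no limit of $v$ is a layer, then $v$ is constant.
\item[(iii)] All one dimensional limits of $v$ have the same value of $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is the compactness argument of \cite{LWWW}. A limit with $|B|=0$ in $B_1$ has $n-1$ independent directional derivatives that vanish on an open set. By unique continuation it is one dimensional.

Take $\eps$ small and let $\mathcal A=\{X:\int_{B_1(X)}|B(v)|^2\ge\delta_0\}$. By \eqref{SZ},
\[\int_{\mathcal A}\eta^2\le CR^{-2}\int|\nabla v|^2\eta^2,\qquad|\mathcal A\cap B_\rho(X)|\le C\rho^{n-2}\quad(\rho\ge1).\]
In case (ii) we have $W''(v)\ge c$ outside $\mathcal A$. Testing the equation for $\partial_iv$ with $\eta^2\partial_iv$ gives $\int W''(v)|\nabla v|^2\eta^2\le\int|\nabla v|^2|\nabla\eta|^2$. Hence $\int|\nabla v|^2\eta^2\le CR^{-2}\int|\nabla v|^2\eta^2$, and $\nabla v=0$.

For (iii), fix the value of $P$ on one such limit. Let $F$ be smooth, equal to $1$ near this value and to $0$ near the other possible values. Outside $\mathcal A$ we have $F(P)\in\{0,1\}$ and $\nabla F(P)=0$. By the Poincar\'e inequality, the average of $F(P)$ on $B_\rho(X)$ is within $C/\rho$ of $\{0,1\}$. It is continuous in $X$ and close to $1$ for some $X$. For large $\rho$ it is thus close to $1$ for all $X$, which excludes the other values.
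\end{proof}

Let $u$ be a nonconstant bounded stable solution. Some limit of $u$ is a layer. By (A2) we may assume that $W\ge0$ and that $W$ vanishes at the ends of this layer. By Modica's theorem, $u$ takes its values in one component of $\{W>0\}$, which must be the range of the layer. After an affine change of $u$, this component is $(-1,1)$. By Lemma \ref{l:limits}(iii), every one dimensional limit is $\pm1$ or a layer joining $-1$ and $1$.

Let $g$ be the increasing layer, translated so that $\int tg'(t)^2dt=0$. Set
\[\mu=g'^2,\qquad\sigma=\int_\R\mu,\qquad\beta=-\frac{g''}{g'},\qquad b(z)=\int_z^\infty t\mu(t)\,dt,\qquad\omega_\pm=W''(\pm1)^{1/2}.\]
Then $\mu'=-2\beta\mu$ and $0<b\le C(1+|z|)\mu$. As $z\to\pm\infty$ we have $\beta\to\pm\omega_\pm$ and $1\mp g\sim a_\pm e^{-\omega_\pm|z|}$, with exponentially small relative errors. All derivatives of $\beta$ decay exponentially. We write
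\[u=g(z),\qquad w=1-|\nabla z|^2,\qquad p=\mu(z)w=2P,\qquad\Sigma=\{z=0\},\qquad\delta=\dist(\cdot,\Sigma).\]
Modica's inequality says that $0\le w\le1$.

A limit of $u$ taken along points with $\delta\to\infty$ stays on one side of $g(0)$. By Lemma \ref{l:limits}(ii) it is constant, hence equal to $\pm1$. Since $W''(\pm1)>0$, the usual exponential barrier gives
\begin{equation}\label{tail}
|z|\ge c\delta-C,\qquad e(u)\le\mu(z)\le Ce^{-c\delta}.
\end{equation}

\subsection{Pointwise estimates}
The equation becomes $\Delta z=-\beta w$. Differentiating it gives
\begin{gather}
\Delta w-2\beta\nabla z\cdot\nabla w-2\beta'|\nabla z|^2w=-2|\nabla^2z|^2,\label{eqw}\\
\cL p:=\Delta p+2\beta\nabla z\cdot\nabla p=2\mu\big((\Delta z)^2-|\nabla^2z|^2\big).\label{eqp}
\end{gather}
Also $\Delta g'(z)-W''(u)g'(z)=\beta'wg'(z)$. So \eqref{stab} with $\psi=g'(z)\phi$ reads
\begin{equation}\label{stabp}
\int\beta'(z)\,p\,\phi^2\le\int\mu(z)|\nabla\phi|^2.
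\end{equation}
For general $W$ the weight $\beta'$ may change sign. On level sets of $z$ we use $\nu=\nabla z/|\nabla z|$, $A=-\nabla\nu$ and $H=\operatorname{tr}A$. A direct computation gives
\begin{equation}\label{Hp}
H=-\frac{\partial_\nu p}{2\mu(1-w)}.
\end{equation}

\begin{lemma}\label{l:harnack}
For $j\ge1$ we have $|\nabla^{j+1}z|^2+|\nabla^jw|\le C_jw$ in $\R^n$.
\end{lemma}
\begin{proof}
Since $|\nabla z|\le1$, all derivatives of $z$ of positive order are bounded. By \eqref{eqw} and the weak Harnack inequality, $\int_{B_4(X)}w\le Cw(X)$. Testing \eqref{eqw} with a cut-off function then gives $\int_{B_3(X)}|\nabla^2z|^2\le Cw(X)$.

We have $\Delta\nabla^2z=-\nabla^2(\beta w)$ and $\nabla w=-2\nabla^2z\,\nabla z$. Thus $(w,\nabla^2z)$ solves a homogeneous linear system with principal part $\Delta$, whose coefficients are bounded with all their derivatives. Its $C^j(B_2(X))$ norms are therefore at most $C_jw(X)^{1/2}$. The right side of \eqref{eqw} is then $O(w(X))$ in every $C^j(B_2(X))$, and interior estimates give the bound on $\nabla^jw$.
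\end{proof}

If $w$ vanishes somewhere, then $w\equiv0$, $z$ is affine, and we are done. \emph{From now on we assume $w>0$.} Then $|\nabla\log w|\le C$. Where $w\le1/2$, the lemma, \eqref{Hp} and the identity $\nabla w=-2\nabla^2z\nabla z$ give
\begin{equation}\label{basic}
|A|^2+|H|+|\nabla H|+|\nabla^2z+A|+|\partial_\nu\nabla^2z|\le Cw.
\end{equation}

\begin{lemma}\label{l:touch}
Let $B_t(X_0)\subset\{z>0\}$, with $t$ large. For each fixed $K$,
\[z(X)\ge t-|X-X_0|-C_K/t\quad\text{whenever }t-|X-X_0|\le K.\]
If $y\in\Sigma\cap\partial B_t(X_0)$, then $w+|\nabla^2z|\le C/t$ in $B_2(y)$. The same holds for $-z$.
\end{lemma}
\begin{proof}
Outside the ball, the first claim follows from $|\nabla z|\le1$. Let $\Phi(0)=0$ and
\[\Phi'^2=1-\frac1{\mu(\Phi)}\Big(\frac{8m}t\int_\Phi^\infty\mu+t^{-2}\Big),\qquad\Phi'\ge0.\]
Then $\Phi''+\beta(\Phi)(1-\Phi'^2)=4m/t$, and $\Phi$ reaches a maximum of order $\log t$ in a time of order $\log t$. We continue it as a constant after that time. For $t/2\le t'\le t$, the function $g(\Phi(t'-|X-X_0|))$ is a $C^{1,1}$ subsolution in $B_{t'}(X_0)$. By \eqref{tail} it lies below $u$ when $t'=t/2$. By the strong maximum principle it stays below $u$ up to $t'=t$. This proves the first claim.

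Take $y$ as the origin and $e_n$ as the inner normal of the ball. Then $z-x_n\ge-C/t$ in $B_5$, this function vanishes at $0$, and
\[\Delta(z-x_n)=\beta\,(\nabla z+e_n)\cdot\nabla(z-x_n).\]
The Harnack inequality and interior estimates give the second claim.
\end{proof}

\subsection{Sheets and their interaction}
Define
\[s(X)=\inf_{y\in\Sigma}\max\{|X-y|,\,w(y)^{-1/2}\}.\]
This function is $1$-Lipschitz, and $w\le s(X)^{-2}$ on $\Sigma\cap B_{s(X)}(X)$. Until \S\ref{s:reach}, $o(1)$ denotes a quantity that tends to zero uniformly as $s\to\infty$.

Let $x\in\Sigma$ with $s=s(x)$ large. Then $|A|\le C/s$ on $\Sigma\cap B_s(x)$. Two disjoint graphs with this curvature bound that come within distance $d$ have tangent planes at an angle $O(\sqrt{d/s})$. So for a small constant $c_0$, the set $\Sigma\cap B_{10c_0s}(x)$ consists of finitely many graphs of small slope over $T_x\Sigma$. We call them \emph{sheets}. Consecutive sheets have opposite orientations.

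Let $d_\pm(x)$ be the distance from $x$ to the next sheet on the side of $\pm\nu(x)$, attained at $x_\pm$. We set $d_\pm=\infty$ if there is no such sheet within distance $c_0s$. The maps $x\mapsto x_\pm$ are injective, with Jacobian $1+O(d_\pm/s)$. When $d_\pm\ll s$,
\begin{equation}\label{pair}
0\le d_\pm(x)-d_\pm(x_\pm)\le Cd_\pm^2/s.
\end{equation}
For a function $\xi$ on $\Sigma$ we write $\xi_\pm(x)=\xi(x_\pm)$, and $\xi_\pm=0$ if $d_\pm=\infty$. Finally, let
\[q_\pm=4a_\pm^2\omega_\pm^2e^{-\omega_\pm d_\pm},\qquad Z=\log^2s,\qquad L=Z^6,\qquad\bar w(x)=L^{-m}\int_{\Gamma\cap B_L(x)}w,\]
where $\Gamma$ is the sheet through $x$. We use coordinates $(x',x_n)$ with origin $x$ and $e_n=\nu(x)$. The next two lemmas remain true if $s(x)$ is replaced by any smaller large number.

\begin{lemma}\label{l:profile}
Let $d=d_+(x)$ and $\omega=\omega_+$. Then $d\ge c\log s$. For $|x'|\le L$ and $0\le x_n\le\min\{d,Z\}$,
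\[z=-\omega^{-1}\log\big(e^{-\omega x_n}+e^{-\omega(d-x_n)}\big)+O(s^{-c})\quad\text{in }C^2.\]
The corresponding statement holds on the other side.
\end{lemma}
\begin{proof}
Over $|x'|\le2L$, the sheet $\Gamma$ is within $s^{-1/3}$ of $\{x_n=0\}$. If $d\le3Z$, the next sheet is within $s^{-1/3}$ of $\{x_n=d\}$. Otherwise it stays above $\{x_n=3Z-1\}$.

Let $h=c\log s$ with $c$ small. By Lemma \ref{l:harnack}, $w\le s^{-1}$ within distance $4h$ of these sheets. There $|z|$ equals the distance to the sheet up to $O(s^{-1/3})$. In particular $d\ge4h$, and the formula holds within distance $h$ of the sheets.

In the slab $h\le x_n\le\min\{d,3Z\}-h$, \eqref{tail} gives $v:=1-u\le s^{-c}$. Hence $\Delta v=(\omega^2+O(s^{-c}))v$. We compare $v$ with
\[(1\pm s^{-c'})\,a_+\big(e^{-\omega'x_n}+e^{-\omega'(d-x_n)}\big),\qquad\omega'=\omega\mp Cs^{-c},\]
for a small $c'>0$. The lateral boundary has influence $O(e^{-cL})$ on $\{|x'|\le3L/2\}$. If $d>3Z$, the top has influence $O(e^{-3\omega Z/2})$ on $\{x_n\le Z+1\}$. Both are negligible compared with $e^{-\omega Z}$. This gives the formula in $C^0$, and interpolation gives it in $C^2$.
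\end{proof}

Put $\tau=d/2-x_n$. In the part of this region where $z\ge c\log s$, the lemma gives
\begin{equation}\label{mid}
\mu=(1+O(s^{-c}))\,q_+\cosh^2\omega\tau,\qquad w=\cosh^{-2}\omega\tau+O(s^{-c}).
\end{equation}
Let $Z_\pm=\min\{d_\pm/2-c_1\log s,\ Z/2\}$, with $c_1$ small compared with the constants above. Let $\cD_\ell$ be the component of $\{|x'|<\ell,\ -Z_-<z<Z_+\}$ containing $x$. Then
\begin{equation}\label{tube}
w\le s^{-c}\ \text{ in }\cD_L,\qquad p=(1+O(s^{-c}))q_\pm+O(e^{-cZ})\ \text{ on }\partial\cD_L\cap\{z=\pm Z_\pm\}.
\end{equation}

\begin{lemma}\label{l:mp}
Let $\ell+Z^4\le L$. Suppose $|F|\le C$ and $|\cL F|\le\gamma_1\mu+\gamma_2$ in $\cD_{\ell+Z^4}$, and $|F|\le\gamma_3$ on its top and bottom. Then
\[|F|\le C\gamma_1b(z)+CZ\gamma_2+\gamma_3+e^{-Z}\quad\text{in }\cD_\ell.\]
The same is true if $Z_\pm$ are decreased.
\end{lemma}
\begin{proof}
For functions of $z$ we have $\cL G=(1-w)G''+(2-3w)\beta G'$. Hence $\cL b=-\mu(1-w-\beta zw)\le-\mu/2$. With suitable constants, $b_1=C_1(Z+2-\sqrt{1+z^2})+C_2b$ satisfies $1\le b_1\le CZ$ and $\cL b_1\le-1$. For any $x^0$, the function $b_1(z)\sum_{i\le m}\cosh((x_i-x^0_i)/Z^2)$ is then a supersolution. It exceeds $e^{cZ^2}$ when $|x'-x^0|=Z^4$. The maximum principle gives the claim.
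\end{proof}

Below, $\cE$ denotes any quantity bounded by $o(1)(w(x)+\bar w(x))+Cs^{-20}$.

\begin{proposition}\label{p:force}
In $\cD_2$ we have $p=p^0(z)+\cE$, where
\[p^0(z)=q_-+\frac{q_+-q_-}\sigma\int_{-\infty}^z\mu+2|A(x)|^2b(z).\]
At $x$,
\begin{equation}\label{force}
H=\frac{q_--q_+}{2\sigma}+\cE,\qquad cw-|\cE|\le|A|^2+q_++q_-\le Cw+|\cE|.
\end{equation}
\end{proposition}
\begin{proof}
Let $Q=|A(x)|^2+q_++q_-$ and $p^*=\sup_{\cD_{\ell+1}}p$, where $\ell+1\le Z^5$. Follow the gradient line of $z$ from $X\in\cD_\ell$ to its foot $X_0\in\Gamma$. By \eqref{basic} and \eqref{tube},
\[|\nabla^2z(X)+A(X_0)|\le Cw(X_0)+C\int w\,|dz|\le C\min\{p^*/\mu(z(X)),\ Zs^{-c}\}.\]
Since $|A|\le C/s$ on $\Gamma$, \eqref{eqp} gives $\cL p=-2\mu|A(X_0)|^2+O(s^{-c}p^*)$, with a smaller $c$. On the other hand, $\cL p^0=-2\mu|A(x)|^2+O(s^{-c}Q)$. On the top and bottom, $|p-p^0|\le Cs^{-c}Q+Ce^{-cZ}$.

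Let $\Omega=\osc_{\Gamma\cap B_{2Z^5}}|A|^2$. Lemma \ref{l:mp} yields
\[\sup_{\cD_{\ell-Z^4}}|p-p^0|\le s^{-c}\sup_{\cD_{\ell+1}}|p-p^0|+C\Omega+s^{-c}Q+e^{-cZ}.\]
After a fixed number of iterations, $|p-p^0|\le C\Omega+Cs^{-c}Q+Cs^{-20}$ in $\cD_2$.

To bound $\Omega$, note that $w\le\min\{s^{-2},CL^m\bar w\}$ on $\Gamma\cap B_{L/2}$, by Lemma \ref{l:harnack}. Thus $L(|H|+|\nabla H|)\le\bar w^{1/2}$ there. The $L^2$ average of $|A|$ on $\Gamma\cap B_L$ is at most $C\bar w^{1/2}$. Schauder estimates for the graph $\Gamma$ at scale $L$ give $|A|\le C\bar w^{1/2}$ and $\osc A\le C(Z^5/L)^{1/2}\bar w^{1/2}$ on $\Gamma\cap B_{2Z^5}$. So $\Omega=o(1)\bar w$.

Since $p^0(0)$ is comparable to $Q$, we obtain the formula for $p$ and the second part of \eqref{force}. Interior estimates for $\cL$ give $|\nabla(p-p^0)|\le|\cE|$ at $x$. The formula for $H$ follows from \eqref{Hp} and $b'(0)=0$.
\end{proof}

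We shall also use that, for $\xi$ supported where $s$ is large,
\begin{equation}\label{avg}
\int_\Sigma\bar w\xi^2\le C\int_\Sigma w\xi^2+o(1)\int_\Sigma|\nabla\xi|^2.
\end{equation}
This follows from Fubini's theorem and the Poincar\'e inequality at scale $L$, since $L^2w=o(1)$.

\subsection{Stability on the sheets}
Fix $K>0$. We extend a Lipschitz function $\xi$ from $\Sigma$ to the region where $s$ is large. Given $X$ with $\delta(X)\le Z/2$, let $x_1$ be a nearest point of $\Sigma$. Let $x_2$ be the nearest point of the sheet on the other side of $X$. Put $\tau=(|X-x_2|-|X-x_1|)/2$, and $\tau=\infty$ if there is no such sheet. With $\omega=\omega_\pm$ according to the sign of $z(X)$, set
\[\Theta(\tau)=\min\Big\{1,\ \frac12+\frac{\tanh\omega\tau}{2\tanh\omega K}\Big\},\qquad\phi=\big(1-\chi_0(4\delta/Z)\big)\big(\Theta\xi(x_1)+(1-\Theta)\xi(x_2)\big).\]
We put $\phi=0$ where $\delta\ge Z/2$. The function $\phi$ is Lipschitz.

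We integrate $\mu|\nabla\phi|^2$ along normal segments, for which the Jacobian is $1+o(1)$. Where $\delta\ge Z/4$ we have $\mu\le e^{-cZ}$. Where $\delta<Z/4$ and $\tau\ge K$, the contribution is at most $(\sigma+o(1))\int|\nabla\xi|^2$. Where $\tau<K$ we have $\mu=o(1)$. So there the terms containing $\nabla\xi$ contribute $o(1)\int|\nabla\xi|^2$, and so does the replacement of $\xi(x_2)$ by $\xi_\pm(x_1)$. The remaining term is computed from \eqref{mid} and $\int_0^K\cosh^2(\omega\tau)\Theta'^2d\tau=\omega/(4\tanh\omega K)$. Altogether,
\begin{equation}\label{ext}
\int\mu|\nabla\phi|^2\le(1+o(1))\int_\Sigma\Big(\sigma|\nabla\xi|^2+\sum_\pm\frac{\omega_\pm q_\pm(\xi-\xi_\pm)^2}{4\tanh\omega_\pm K}\Big)+\int_\Sigma s^{-20}\xi^2.
\end{equation}
If $\mu$ is replaced by $|\nabla u|^2=\mu(1-w)$, then by \eqref{mid} the terms with $q_\pm$ gain a factor $\tanh^2\omega_\pm K$.

\begin{proposition}\label{p:stab}
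Let $\eps>0$. Let $\xi\ge0$ be Lipschitz, with compact support in the part of $\Sigma$ where $s$ exceeds a large constant depending on $\eps$. Then
\begin{equation}\label{S1}
\int_\Sigma\Big(|A|^2+\sum_\pm\frac{\omega_\pm}\sigma q_\pm\Big)\xi^2\le(1+\eps)\int_\Sigma\Big(|\nabla\xi|^2+\sum_\pm\frac{\omega_\pm}{4\sigma}q_\pm(\xi-\xi_\pm)^2\Big)+\int_\Sigma s^{-19}\xi^2.
\end{equation}
Moreover, there is a constant $s_0$ such that, if $\xi$ is supported in $\{s\ge s_0\}$,
\begin{equation}\label{S2}
\int_\Sigma(w+\bar w+q_++q_-)\xi^2\le C\int_\Sigma|\nabla\xi|^2+C\int_\Sigma s^{-19}\xi^2.
\end{equation}
\end{proposition}
\begin{proof}
We use $\phi$ in \eqref{stabp}, with $K$ large. Since $\int\beta\mu=0$ and $2\int z\beta\mu=\sigma$, integration by parts gives
\[\int_\R\beta'p^0\,dz=\sigma|A|^2+\omega_+q_++\omega_-q_-.\]
Beyond the levels $\pm Z_\pm$ we have $|\beta'|\le s^{-c}$, and $p\le Cq_\pm+Ce^{-cZ}$ by \eqref{mid}. Proposition \ref{p:force} and \eqref{ext} therefore give \eqref{S1}, with the additional term $\int|\cE|\xi^2$ on the right.

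Since $\xi\ge0$, we have $(\xi-\xi_\pm)^2\le\xi^2+\xi_\pm^2$. By \eqref{pair}, and since $q_\pm\le e^{-cZ}$ when $d_\pm\ge Z$,
\begin{equation}\label{half}
\int q_\pm(\xi-\xi_\pm)^2\le(2+o(1))\int q_\pm\xi^2+\int s^{-20}\xi^2.
\end{equation}
So the interaction terms on the right of \eqref{S1} are only about half of those on the left. Together with \eqref{force} and \eqref{avg}, this gives \eqref{S2}. In turn, \eqref{S2} allows us to absorb $\int|\cE|\xi^2$.
\end{proof}

We fix $s_0$. From now on, surface integrals are taken over $\Sigma_0=\Sigma\cap\{s\ge s_0\}$. The area of $\Sigma_0$ in a unit ball is bounded.

The next estimate concerns one side of the sheets. We state it for the side $+$ and write $d,q,\omega$ for $d_+,q_+,\omega_+$. For $T\ge1$ let
\[\xi=e^{-\Lambda(d)},\qquad\Lambda(0)=0,\qquad\Lambda'(d)=\min\{3\omega/2,\ (T+d)/T^2\}.\]

\begin{proposition}\label{p:toda}
There are $s_2$ and $C$, independent of $T$, such that every Lipschitz $\chi\ge0$ with compact support in $\Sigma\cap\{s\ge s_2,\ s\ge d^{1+\alpha}\}$ satisfies
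\[\int(w+q)\xi^2\chi^2\le C\int_{\{d<\infty\}}\xi^2\big(|\nabla\chi|^2+s^{-2}(\chi-\chi_+)^2+s^{-19}\chi^2\big).\]
\end{proposition}
\begin{proof}
Denote the last integral by $J$ and put $\psi=\xi\chi$. The ambient distance to the next sheet has Laplacian at most $-H(x_+)$ at $x$. Its second derivative in the direction $\nu(x)$ is $O(s^{-1}|\nabla d|^2)$. Restricting it to the sheet through $x$ and using \eqref{force}, we get
\begin{equation}\label{gap}
\Delta d\le-H(x)-H(x_+)+Cs^{-1}|\nabla d|^2\le\frac q\sigma+|\cE(x)|+|\cE(x_+)|+Cs^{-1}|\nabla d|^2.
\end{equation}
Let $\zeta(d)=\int_d^\infty\xi'^2$. From $\Lambda'\le3\omega/2$ and $\Lambda''\le\Lambda'^2$ we obtain
\[\zeta\le\tfrac34\omega\xi^2,\qquad\zeta\le\xi|\xi'|.\]
Multiply \eqref{gap} by $(1+d^{-\alpha/2})\zeta\chi^2$ and integrate by parts. The derivative of $d^{-\alpha/2}$ absorbs the last term of \eqref{gap}, because $s\ge d^{1+\alpha}$ and $d$ is large. The term with $\nabla\chi$ is handled by Young's inequality and $\zeta\le\xi|\xi'|$. We find
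\[\int|\nabla\psi|^2\le\frac{4\omega}{5\sigma}\int q\psi^2+C\int\big(|\cE(x)|+|\cE(x_+)|\big)\psi^2+CJ.\]
By \eqref{pair}, $\psi\le\psi_++\xi|\chi-\chi_+|$. Changing variables and using \eqref{S2}, the middle term is at most $o(1)\int|\nabla\psi|^2+CJ$.

Now apply \eqref{S1} to $\psi$. By \eqref{half}, the terms with $q_-$ can be dropped. Where $d\le Z$, \eqref{pair} gives $(\psi-\psi_+)^2\le o(1)\psi^2+C\xi^2(\chi-\chi_+)^2$, and $q\le Cs^{-2}$ by \eqref{force}. Hence
\[\frac\omega\sigma\int q\psi^2\le\frac{11}{10}\int|\nabla\psi|^2+CJ.\]
The two inequalities give $\int|\nabla\psi|^2\le CJ$, and \eqref{S2} concludes the proof.
\end{proof}

\subsection{The bad set}\label{s:decay}

\begin{proposition}\label{p:decay}
There is $\eps_0>0$ such that $\cB=\{x\in\Sigma:w(x)\ge\eps_0\}$ is nonempty. With $\varrho=\dist(\cdot,\cB)$,
\[c(1+\varrho)\le s\le C(1+\varrho)\quad\text{in }\R^n.\]
\end{proposition}
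\begin{proof}
We claim that there are $\eps_0$ and $K_0$ with the following property. If $x\in\Sigma$ and $w(x)<\eps_0$, then some $y\in\Sigma$ with $|y-x|\le K_0w(x)^{-1/2}$ has $w(y)\ge4w(x)$. Iterating this gives $\varrho\le2K_0w^{-1/2}$ on $\Sigma$, and the proposition follows.

If the claim fails, there are $x_j\in\Sigma$ with $\rho=w(x_j)^{-1/2}\to\infty$ and $w\le4\rho^{-2}$ on $\Sigma\cap B_{j\rho}(x_j)$. Rescale by $\rho$ around $x_j$. By \eqref{basic}, the curvature and $\nabla H$ stay bounded, and $H\to0$. So a subsequence of the components through $x_j$ converges, in the pointed intrinsic $C^2$ sense, to a complete two-sided minimal immersion. It is stable by \eqref{S1} and \eqref{half}, hence a hyperplane by the Bernstein theorem. Thus $|A(x_j)|=o(1/\rho)$. By \eqref{force} we may assume that $q_+(x_j)\ge c\rho^{-2}$.

The same argument applies at $(x_j)_+$, which is at distance $O(\log\rho)$ from $x_j$. For any fixed $K$, the sheets $\Gamma,\Gamma'$ through these two points therefore extend as consecutive graphs of slope $o(1)$ over a disc of radius $4K\rho$. Their height difference solves a uniformly elliptic equation with right side $O(\rho^{-2})$. It is at least $2\omega_+^{-1}\log\rho-C$, because $q_+\le C\rho^{-2}$. By the Harnack inequality, it is at most $2\omega_+^{-1}\log\rho+C_K$ for $|x'|\le2K\rho$. For $|x'|\le\rho$ this holds with a constant independent of $K$, so $q_+\ge c\rho^{-2}$ there.

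Use Proposition \ref{p:toda} with $T=1$, so that $\xi^2$ is comparable to $q_+^3$. Take $\chi=\vartheta^4$ on $\Gamma\cup\Gamma'$ and $\chi=0$ elsewhere, where $\vartheta=1-\chi_0(|x'|/K\rho)$. We get
\[\int q_+^4\vartheta^8\le C(K\rho)^{-2}\int q_+^3\vartheta^6+o(\rho^{m-8}).\]
By Young's inequality, $c\rho^{m-8}\le C(K\rho)^{m-8}+o(\rho^{m-8})$. This is false for large $K$.
\end{proof}

We place the origin in $\cB$ and define
\[N=\int_{\{\varrho\le1\}}\eta^2\,dX\ge c.\]
For all $t\ge1$,
\begin{equation}\label{vol}
\int_{\{s\le t\}}\eta^2\,dX\le Ct^nN.
\end{equation}
For $t\le R$ this follows by covering, and for $t\ge R$ from $\int\eta^2\le CR^n$. In particular, the integral of $s^{-19}\eta^2$ over $\{s\ge t\}$, in $\R^n$ or on $\Sigma_0$, is at most $Ct^{-12}N$. Since $s\le C(1+|X|)$, the weight $\eta$ is constant up to a factor $1+o(1)$ on balls of radius $L$.

The next inequality differs from \eqref{S1} in that the bad set appears with the good sign.

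\begin{lemma}\label{l:global}
There is $s_1$ with the following property. If $R$ is large and $\xi:\Sigma\to[0,1]$ is Lipschitz with $\xi=1$ on $\{s\le s_1\}$, then
\[c\Big(N+\int w\xi^2\eta^2\Big)+\int_{\{s\ge s_1\}}|A|^2\xi^2\eta^2\le1.01\int|\nabla\xi|^2\eta^2+\frac C{R^2}\int\xi^2\eta^2.\]
\end{lemma}
\begin{proof}
Put $I=\int|\nabla\xi|^2\eta^2$. Applying \eqref{S2} to $\xi\eta\chi_0(s/s_0)$ gives
\begin{equation}\label{crude}
\int(w+q_++q_-)\xi^2\eta^2\le C_1\Big(I+N+R^{-2}\int\xi^2\eta^2\Big),
\end{equation}
with $C_1$ independent of $s_1$.

Fix $\eps>0$. Let $\phi$ be the extension of $\xi$ with $K$ small, and let $\chi=\chi_0(4s/s_1)$. We use $\eta(1-\chi+\chi\phi)$ in \eqref{SZ}. Where $s\le s_1/2$, the function $1-\chi+\chi\phi$ equals $1$ except at points with $s\ge s_1/4$ and $\delta\ge Z/4$. At such points $\mu\le e^{-cZ}$. So by \eqref{ext} and the sentence after it, the right side of \eqref{SZ} is at most
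\[(\sigma+\eps)I+\eps\int(q_++q_-)\xi^2\eta^2+\eps N+CR^{-2}\int\xi^2\eta^2,\]
provided $K$ is small, then $s_1$ is large, and then $R$ is large.

On the left side, Lemma \ref{l:limits}(i) gives $\int_{B_1(y)}|B(u)|^2\ge c$ for $y\in\cB$. These balls contribute at least $c_2N$, with $c_2$ independent of $\eps$. Next, $|B(u)|^2=\mu(|\nabla^2z|^2-|\nabla^2z\,\nu|^2)$. By \eqref{basic}, this equals $\mu(|A(x)|^2+o(1)w(x))$ on a normal segment of fixed length through $x$. So the region $\{s\ge s_1/2\}$ contributes at least $\int_{\{s\ge s_1\}}(\sigma|A|^2-\eps w)\xi^2\eta^2$.

Add $2\eps$ times \eqref{crude} to the resulting inequality, and take $\eps$ small in terms of $C_1$, $c_2$ and $\sigma$.
\end{proof}

\subsection{The reach}\label{s:reach}
At regular points $x\in\Sigma$ define
\[\kappa_\pm(x)=\max\Big\{0,\ \sup_{y\in\Sigma\setminus\{x\}}\frac{\pm2(y-x)\cdot\nu(x)}{|y-x|^2}\Big\}.\]
Thus $1/\kappa_\pm$ is the radius of the largest ball in $\{\pm z>0\}$ tangent to $\Sigma$ at $x$. By Lemma \ref{l:touch} and $w>0$, we have $\kappa_\pm>0$. Let $\lambda_\pm\le\kappa_\pm$ be the positive part of the largest eigenvalue of $\pm A$. We set
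\[k_\pm=\max\{\kappa_\pm,\ \lambda_\pm+\lambda_\pm^{1+\alpha}\},\qquad k=\max\{k_++k_-,\ \tfrac98k_+,\ \tfrac98k_-\},\qquad r=1/k,\]
and $r=0$ at singular points. The function $k$ is continuous on the regular part of $\Sigma$. Where $k\le1$, we have $\max\kappa_\pm\le k\le4\max\kappa_\pm$.

If $w(x_j)\to0$, then $z(x_j+\cdot)$ tends to an affine function, so $r(x_j)\to\infty$. Hence
\begin{equation}\label{wlow}
w\ge c(t)>0\quad\text{on }\{r\le t\}.
\end{equation}

\begin{lemma}\label{l:single}
Let $\eps>0$, and let $t=r(x)$ be large depending on $\eps$. Then $s(x)\ge t^{1-\eps}$, and $\Sigma\cap B_{t^{1-\eps}}(x)$ is a single graph. On this graph, for $0\le j\le2$,
\[|\nabla^jA|=O(t^{-1-j+}),\qquad|\nabla^jH|=O(t^{-2-j+}).\]
\end{lemma}
\begin{proof}
We may assume that $\eps$ is small. Let $x=0$ and $\nu(x)=e_n$, so that $|x_n|\le|X|^2/2t$ on $\Sigma$.

\emph{Step 1: one sheet.} Let $M_0$ be the value of $M(\infty)$ for a layer. Lemma \ref{l:touch}, applied to both tangent balls, gives $z-x_n\to0$ on $B_{2t^{1/4}}\cap\{|x_n|\le K\}$ for each $K$, as $t\to\infty$. With \eqref{tail} we get $M(t^{1/4})\le M_0+o(1)$.

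The tensor $S=e(u)\,\mathrm{Id}-\nabla u\otimes\nabla u$ is divergence free and satisfies $0\le S\le e(u)\,\mathrm{Id}$. Testing with $x_n\phi^2e_n$ gives $\int S_{nn}\phi^2\le4\int x_n^2e(u)|\nabla\phi|^2$. Here $S_{nn}=P+\sum_{i\le m}u_i^2$. So \eqref{mono} and \eqref{tail} imply, for $t^{1/4}\le\rho\le t^{1-\eps/2}$,
\[M(2\rho)-M(\rho)\le C\rho^{-m-2}\int_{B_{4\rho}}x_n^2e(u)\le Ct^{-\eps}(M(4\rho)+1).\]
Summing over dyadic radii gives $M(\rho)\le M_0+o(1)+Ct^{-\eps}\log t\,M(4\rho)$. We iterate this a fixed number of times and use $M(\rho)\le C\rho$. The result is $M(t^{1-2\eps/3})\le M_0+o(1)$.

Suppose that $\cB$ meets $B_{t^{1-3\eps/4}}$ along a sequence $t\to\infty$. By monotonicity, a limit of $u$ centered at these bad points has $M(\infty)\le M_0$. By Wang's theorem it is one dimensional, which contradicts $w\ge\eps_0$. Hence $s(x)\ge ct^{1-3\eps/4}$. Every sheet that meets $B_{t^{1-\eps}}$ crosses the $x_n$-axis inside $B_t$, and this can only happen at $0$. So there is just one such sheet.

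\emph{Step 2: derivatives.} Since $\eps$ is arbitrary, it suffices to prove the bounds with $\rho=t^{1-\eps}$ in place of $t$, on a ball of radius $c\rho$. We use Lemmas \ref{l:profile} and \ref{l:mp} at scale $\rho$, around every point of the sheet. We work in the tube $\{|x'|\le c\rho,\ |z|\le cZ\}$, where $Z=\log^2\rho$, and we decrease $c$ finitely many times. The boundary terms in Lemma \ref{l:mp} are then $O(e^{-c'Z}\mu)$ in the smaller tube.

Initially $w\le\rho^{-c}$. By \eqref{basic}, $|\nabla^2z|\le C/\rho+CZ\sup w$. Lemma \ref{l:mp}, applied to \eqref{eqp}, bounds $w$ in a smaller tube by $CZ\rho^{-2}+CZ^3(\sup w)^2$. After finitely many steps, $w=O(\rho^{-2+})$.

Write the level sets as $x_n=U(x',z)$. Use $(x',z)$ as coordinates, and let $\partial$ denote derivatives in $x'$. We prove by induction on $j$ that
\begin{equation}\label{Ij}
|\partial^i\partial_z^lw|=O(\rho^{-2-\min\{i,j\}+})\quad\text{for all }i,l\ge0.
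\end{equation}
For $j=0$ this is Lemma \ref{l:harnack}. Assume it for $j$. By \eqref{Hp}, the mean curvature of the level sets is linear in $(w,\partial w,\partial_zw)$, with coefficients that are smooth in $(\partial U,w,z)$. We apply Schauder estimates on each level set, at scale $\rho$ with a small H\"older exponent and then at unit scale. With $U_z^2=(1+|\partial U|^2)/(1-w)$, they give
\[|\partial^i\partial_z^l\partial U|=O(\rho^{-\min\{i,j+2\}+})\quad\text{for }i\ge1,\ l\ge0.\]
In these coordinates the coefficients of $\cL$ are smooth in $(\partial U,w,z)$. The Hessian $\nabla^2z$ is linear in $(\partial^2U,\partial w,\partial_zw)$, with coefficients of the same kind. So for $i\le j+1$, applying $\partial^i$ to a coefficient gives $O(\rho^{-i+})$, and applying it to $\nabla^2z$ gives $O(\rho^{-1-i+})$.

Differentiating \eqref{eqp}, we find that $\cL\,\partial^{j+1}p$ and all its derivatives are $O(\mu\rho^{-3-j+})$. Lemma \ref{l:mp} and interior estimates give \eqref{Ij} for $j+1$. The case $j=2$ contains the required bounds.
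\end{proof}

\begin{proposition}\label{p:reach}
For $t_1$ large, the function $\sqrt r$ is locally semiconcave on $\{r>t_1\}$. Its gradient is bounded where $r$ is bounded, and
\begin{equation}\label{reach}
\Delta\sqrt r\le\tfrac12\sqrt r\,\big(|A|^2+Cr^{-\alpha/4}w+G\big)
\end{equation}
in the sense of distributions. Here $G\ge0$ satisfies, for $t_1\le t\le R$,
\begin{equation}\label{G}
\int_{\{t\le r\le2t\}}G\eta^2\le Ct^{-1/2}\int_{\{r\le Ct\}}w\eta^2.
\end{equation}
\end{proposition}
\begin{proof}
Fix $x$ with $t=r(x)$ large. Choose one of the three expressions in the definition of $k$ that attains the maximum. Each $k_\pm$ occurring in it is at least $k/9$. For such a $k_\pm$ and any $v\in T_x\Sigma$, we construct a smooth $\tilde k\le k_\pm$ near $x$, with equality at $x$, such that at $x$
\begin{equation}\label{support}
\Delta\tilde k+|A|^2k_\pm\ge4v\cdot\nabla\tilde k-2(k_\pm\mp A)(v,v)-\tfrac1{20}k|v|^2-k\big(Ct^{-\alpha/4}w+G_\pm\big).
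\end{equation}
We treat the sign $+$, and write $\kappa=\kappa_+$ and $\lambda=\lambda_+$.

\emph{Case 1: $k_+=\lambda+\lambda^{1+\alpha}$.} Then $w\ge c|A|^2\ge ct^{-2}$. Let $e_1$ be a unit eigenvector for $\lambda$, and $A_{111}=\nabla A(e_1,e_1,e_1)$. For the point $y$ of the graph above $he_1$, Lemma \ref{l:single} gives
\[\frac{2(y-x)\cdot\nu}{|y-x|^2}=\lambda+\tfrac13A_{111}h+O(t^{-3+}h^2).\]
The left side is at most $\lambda+\lambda^{1+\alpha}$. Taking $h=\pm t^{1-\alpha/2}$, we get $A_{111}=O(t^{-2-\alpha/2+})$.

In normal coordinates, let $\tilde\lambda=A(E,E)/|E|^2$ with $E=e_1+x_1(v-v_1e_1)$, where vectors are extended by radial parallel transport. We use the Codazzi equations and Simons' identity $\Delta A=\nabla^2H+HA^2-|A|^2A$. They give
\[\Delta\tilde\lambda+|A|^2\lambda=4v\cdot\nabla\tilde\lambda-2(\lambda-A)(v,v)-4v_1A_{111}+\nabla^2H(e_1,e_1)+H\lambda^2.\]
The last three terms are at least $-\frac1{40}k|v|^2-Ct^{-\alpha/4}kw$. The function $\lambda\mapsto\lambda+\lambda^{1+\alpha}$ is convex, with derivative $1+O(t^{-\alpha})$. So $\tilde k=\tilde\lambda+\tilde\lambda^{1+\alpha}$ satisfies \eqref{support} with $G_+=0$.

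\emph{Case 2: $k_+=\kappa>\lambda+\lambda^{1+\alpha}$.} Then $\kappa-A\ge ct^{-1-\alpha}$, and the supremum defining $\kappa$ is attained at some $y\ne x$. Put $\ell=y-x$. By Taylor's formula and Lemma \ref{l:single}, $|\ell|^{-1}=O(t^{-1+\alpha+})$. By Lemma \ref{l:touch}, $\Sigma$ is smooth near $y$, with curvature at most $C/t$.

The reflection in $\ell^\perp$ takes $T_x\Sigma$ to $T_y\Sigma$, and $\nu(x)$ to $\nu(y)=\nu(x)-\kappa\ell$. Combining it with the two exponential maps, we get a local map $\hat x\mapsto\hat y$. Define $\tilde k$ by
\[\tilde k(\hat x)\,|\hat y-\hat x|^2=2(\hat y-\hat x)\cdot\nu(\hat x).\]
At $x$ we have
\[\partial_i\ell=-2\ell_i\ell/|\ell|^2,\qquad\Delta\ell=H(y)\nu(y)-H(x)\nu(x),\qquad\Delta\nu=-|A|^2\nu-\nabla H.\]
Let $a$ be the tangential part of $2\ell/|\ell|^2$. Differentiating the definition of $\tilde k$ twice gives $\nabla\tilde k=(\kappa-A)a$ and
\[\Delta\tilde k+|A|^2\kappa=2(\kappa-A)(a,a)-a\cdot\nabla H+\kappa^2H(x)+\frac{2(H(y)-H(x))}{|\ell|^2}.\]
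For any fixed small $\eps>0$,
\[|a\cdot\nabla H|\le\eps(\kappa-A)(a,a)+Ct^{1+\alpha}|\nabla H|^2,\qquad|\nabla H|^2\le w\,O(t^{-3+}).\]
Also $(2-\eps)(\kappa-A)(a,a)\ge4v\cdot\nabla\tilde k-\frac4{2-\eps}(\kappa-A)(v,v)$. With $|H|\le Cw$, this proves \eqref{support} with $G_+=t^{-1+3\alpha}w(y)$.

\emph{The inequality.} For $v=0$, these functions $\tilde k$ have $C^2$ bounds that are uniform where $r$ is bounded. So $k$ is locally semiconvex, with the stated gradient bound. At a point where $k$ is twice differentiable, take $v=\nabla k/k$. If $k=k_++k_-$, add the two inequalities \eqref{support}. The terms $A(v,v)$ cancel. If $k=\frac98k_\pm$, then $k_\mp\le\frac18k_\pm$, so $k_\pm\mp A\le\frac98k_\pm$. In all cases,
\[\Delta k+|A|^2k\ge\frac32\frac{|\nabla k|^2}k-k\big(Ct^{-\alpha/4}w+G\big),\qquad G=2(G_++G_-).\]
This is \eqref{reach} almost everywhere. The singular part of $\Delta k$ is nonnegative, so \eqref{reach} holds in distributions.

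\emph{Proof of \eqref{G}.} Consider two pairs $(x,y)$ and $(\hat x,\hat y)$ as in Case 2, with $r(x),r(\hat x)\in[t,2t]$ and $|y-\hat y|\le1$. The ball tangent at $x$ and $y$ is also the largest one tangent at $y$. So $\kappa_+(y)=\kappa_+(x)$, and likewise for the other pair.

By Lemma \ref{l:touch}, both $|\nu(y)-\nu(\hat y)|$ and $|(y-\hat y)\cdot\nu(y)|$ are at most $C/t$. Use $x$ as a competitor in $\kappa_+(\hat y)$, and $\hat x$ in $\kappa_+(y)$. This gives $|\kappa_+(y)-\kappa_+(\hat y)|=O(t^{-2+\alpha+})$. So the centers of the two balls are at distance $O(t^{\alpha+})$. The same comparison shows that $r\le Ct$ on $\Sigma\cap B_1(y)$.

By Lemma \ref{l:single} and $\kappa-A\ge ct^{-1-\alpha}$, the squared distance to the first center has Hessian at least $ct^{-\alpha}$ on $\Sigma\cap B_{2t^{1-2\alpha}}(x)$. The points $x$ and $\hat x$ are critical for the distances to their respective centers. So if $|x-\hat x|\le t^{1-2\alpha}$, then $|x-\hat x|=O(t^{2\alpha+})$.

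It follows that the points $x$ whose $y$ lies in a given ball of diameter one have total area $O(t^{2n\alpha+2m\alpha+})$, which is at most $Ct^{27\alpha}$. Finally, $w(y)\le C\int_{\Sigma\cap B_1(y)}w$, and $s\ge s_0$ on $B_1(y)$ because $w(y)\le C/t$. Summing over a covering with bounded overlap gives \eqref{G}, since $-1+30\alpha<-1/2$.
\end{proof}

\subsection{The two growth estimates}
Define
\[D(T)=\int_{\{r\le T\}}w\eta^2.\]

\begin{proposition}\label{p:upper}
For $T$ large and $R$ large depending on $T$, we have $D(T)\le CT^{4.1}N$.
\end{proposition}
\begin{proof}
We first record two area bounds. Suppose $t\le d_+\le2t$, or $t\le r\le2t\le R$, on a subset of $\Sigma_0$. The normal segments of length $t/8$ on the side $+$ issuing from this subset are disjoint, with Jacobian bounded below. By \eqref{vol},
\begin{equation}\label{area}
\int_{\{t\le d_+\le2t,\ s\le Ct^{1+\alpha}\}}\eta^2+\int_{\{t\le r\le2t\le R,\ s\le Ct^{1+\alpha}\}}\eta^2\le Ct^{n(1+\alpha)-1}N\le Ct^{6+7\alpha}N.
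\end{equation}

Apply Proposition \ref{p:toda} with $\chi=\eta\,\chi_0(s/s_2)\,\chi_0(s/d^{1+\alpha})$. Let $\mathcal T=\{s\le4s_2\}\cup\{s\le4d^{1+\alpha}\}$. Outside $\mathcal T$ we have $\chi=\eta$, and on $\{d<\infty\}$,
\[|\nabla\chi|^2+s^{-2}(\chi-\chi_+)^2\le C\eta^2\big(R^{-2}+d^{-2}1_{\mathcal T}\big).\]
Since $\xi\le e^{-d/T}$, summing \eqref{area} over dyadic $t$ shows that the term with $1_{\mathcal T}$ contributes at most $CT^{4+7\alpha}N$. The term with $s^{-19}$ contributes at most $CN$.

It remains to treat the term with $R^{-2}$. Let $C'$ be a large constant. Where $q\ge C'R^{-2}$, this term is absorbed by the left side outside $\mathcal T$, and it is bounded by the previous term on $\mathcal T$. Where $q<C'R^{-2}$, we have $\xi^2\le C(T)q^3\le C(T)R^{-6}$, so the contribution is at most $C(T)R^{n-8}$. Hence, for large $R$,
\begin{equation}\label{thin}
\int_{\{d_\pm\le16T,\ s\ge2s_2,\ s\ge2d_\pm^{1+\alpha}\}}w\eta^2\le CT^{4+7\alpha}N.
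\end{equation}
Here we used that $\xi\ge c$ for $d\le16T$, and the same argument on the side $-$.

Now let $r(x)\le T$, and let $C''$ be a large constant. Suppose that $s\ge C''(1+r)^{1+\alpha}$. The sheet through $x$ does not enter the tangent balls of radius $8r$, but $\Sigma$ meets one of them. So $d_+$ or $d_-$ is at most $16r$, and $x$ is counted in \eqref{thin}.

Among the remaining points, those with bounded $r$ contribute at most $CN$. At the others, $w\le s^{-2}\le r^{-2+2\alpha}$ by Lemma \ref{l:single}. By \eqref{area}, they contribute at most $CT^{4+9\alpha}N$.
\end{proof}

\begin{proposition}\label{p:lower}
For $T$ large and $R$ large depending on $T$, we have $D(CT)\ge cT^{4.2}N$.
\end{proposition}
\begin{proof}
Let $t_1\ll t_0\ll T$. Put $\tau=\sqrt r$ and $\theta=(t_0/T)^{4.2}$. Let $\xi=\min\{1,(t_0/r)^{2.1}\}$ for $r\le T$. For $T\le r\le4T$, let $\xi$ decrease to zero linearly in $\tau$, and let $\xi=0$ for $r\ge4T$. By Lemma \ref{l:single}, $\{r\ge t_1\}\subset\{s>s_1\}$ if $t_1$ is large. So Lemma \ref{l:global} applies to $\xi$.

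Set $\zeta(\tau)=\int_\tau^\infty(d\xi/d\tau)^2$. Since $2(2.1)^2/(4\cdot2.1+1)<0.94$,
\[\tfrac12\tau\zeta\le0.94\,\xi^2+\theta\,1_{\{r\le4T\}},\qquad\zeta\le Ct_0^{-1/2}.\]
Multiply \eqref{reach} by $\zeta\,\chi_0(r/t_1)\,\eta^2$ and integrate by parts. The derivative of $\zeta$ produces $\int|\nabla\xi|^2\eta^2$. We estimate the other terms, writing $I_w=\int w\xi^2\eta^2$.

By \eqref{wlow} and the gradient bound on $\tau$, the derivative of $\chi_0(r/t_1)$ contributes at most $C(t_1)t_0^{-1/2}I_w$. For the same reasons, the derivative of $\eta^2$ contributes at most $C(T)R^{-1}D(4T)$.

On $\{r\le Ct\}$ we have $\xi^2|_{r=t}\le C\xi^2+C\theta$. So \eqref{G}, summed over dyadic $t\in[t_1,4T]$, bounds the contribution of $G$ by $Ct_1^{-1/2}(I_w+\theta D(CT))$. Using also $|A|^2\le Cw$, we obtain for large $R$
\[\int|\nabla\xi|^2\eta^2\le0.94\int_{\{s\ge s_1\}}|A|^2\xi^2\eta^2+\big(Ct_1^{-\alpha/4}+C(t_1)t_0^{-1/2}\big)I_w+C\theta D(CT).\]

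We insert this in Lemma \ref{l:global}. The curvature terms are absorbed, because $1.01\cdot0.94<1$. The terms with $I_w$ are absorbed if we fix $t_1$ large and then $t_0$ large, both independent of $T$. By \eqref{wlow}, the last term in Lemma \ref{l:global} is at most $C(T)R^{-2}D(4T)$. What remains, for large $R$, is $cN\le C\theta D(CT)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $u$ is not one dimensional. Then $w>0$ and $N>0$. For each large $T$, Propositions \ref{p:upper} and \ref{p:lower} give $cT^{4.2}N\le CT^{4.1}N$ once $R$ is large. The constants do not depend on $T$ or $R$, so this is impossible for large $T$.
\end{proof}

The corollary on monotone solutions now follows by a known reduction, for which see \cite{FV,OAI}.

\begin{proof}[Proof of Corollary \ref{cor}]
Since $u$ is stable, we may assume $n=8$. The reduction of \S\ref{s:red} holds in every dimension, so we may assume $-1<u<1$. The limits $u^\pm$ of $u$ as $x_8\to\pm\infty$ are stable solutions in $\R^7$. By Theorem \ref{main}, each of them is $\pm1$ or a layer. If $u^\pm=\pm1$, the result is Savin's theorem \cite{Sa}.

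Otherwise, suppose for instance that $u^+$ is a layer. Wells and layers minimize the energy under compactly supported perturbations. By \cite[Theorem 1.3]{JM}, a monotone solution with minimizing limits is itself a minimizer. Since $u<u^+$, the set $\{z>0\}$ lies in a half-space. Its blow-downs are perimeter minimizers that lie in a half-space and touch its boundary at the origin, so they are half-spaces. By Savin's theorem \cite{Sa} that minimizers with asymptotically flat level sets are one dimensional, $u$ is one dimensional.
\end{proof}

\end{document}
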